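\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\DHm}{\operatorname{DH}}
\newcommand{\mult}{\operatorname{mult}}

\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{mcor}[mtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\begin{document}
\title[Dimension-free finiteness for K\"ahler-Ricci shrinkers]{A dimension-free finiteness theorem for shrinking K\"ahler-Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

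\begin{abstract}
We prove that the complete shrinking gradient K\"ahler-Ricci solitons with Gaussian density at least a given positive number fall into finitely many homotopy types, even when the dimension is allowed to vary. No curvature assumption is made. The main step bounds the density in terms of the Ricci eigenvalues at any zero of the soliton vector field. It also shows that a soliton containing a compact analytic set of dimension $k$ has density at most that of $\PP^k\times\C^{n-k}$, with equality only for this product.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
A \emph{shrinking gradient K\"ahler-Ricci soliton}, or \emph{shrinker} for short, is a triple $(M,\,g,\,X)$. Here $(M,\,J,\,g)$ is a complete connected K\"ahler manifold of complex dimension $n$ with K\"ahler form $\omega$, and $X=\nabla^g f$ is a real holomorphic vector field satisfying
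\begin{equation}\label{soliton}
\Ric(g)+\Hess_g(f)=g,\qquad\textrm{equivalently,}\qquad \rho_\omega+i\partial\bar\partial f=\omega.
\end{equation}
We fix the additive constant in $f$ by requiring that $\Delta_g f-X\cdot f+2f=0$. The \emph{Gaussian density} of the shrinker is then
\[
\Theta(M):=(2\pi e)^{-n}\int_M e^{-f}\,\frac{\omega^n}{n!}.
\]
Its logarithm is Perelman's entropy of $g$ \cite{CHI04, LW20}. The density equals $1$ on the flat soliton $\C^n$ and is multiplicative under products, so it can be used to compare shrinkers of different dimensions.

Shrinkers model the Type I singularities of the K\"ahler-Ricci flow \cite{EMT11}, and one would like to know which manifolds carry them. Sun-Zhang \cite{SZ24} showed that every shrinker is a quasi-projective variety, in fact a polarised Fano fibration. Conlon-Deruelle \cite{CD26a} proved that on a resolution of a K\"ahler cone the complex structure forces conical asymptotics, and deduced uniqueness. Uniqueness is now known on every complex manifold \cite{EZ26}; see also \cite{CD26b, LZ26a}. In each fixed dimension, Zhang \cite{Zha26} bounded the density from below, which gives weak compactness by \cite{LLW21}, and Li-Zhang \cite{LZ26b} bounded the scalar curvature. The constants in these estimates depend on $n$.

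In this article, we show that the density alone controls the topology of a shrinker, whatever its dimension. This is a K\"ahler phenomenon. The round spheres are shrinking Ricci solitons with pairwise distinct homotopy types, and their densities tend to $\sqrt{2/e}$ \cite{CHI04}.

\subsection{Main results}
The affinisation map of a shrinker has a distinguished compact fibre $F$, which we call the \emph{core}; see Section \ref{sec-core}. If $M$ is compact, then $F=M$. Our main result is the following.

\begin{mtheorem}[Finiteness in all dimensions at once]\label{thmA}
For each $\theta>0$, the shrinkers of all dimensions with $\Theta\geq\theta$ realise only finitely many homotopy types.

More precisely, such a shrinker $M$ is homotopy equivalent to its core $F$. The dimension $k$ of $F$ and the irreducible components $F_i$ of $F$ satisfy
\[
k+1\leq\frac{e^2}{2\pi\theta^2},\qquad \sum_i(-K_M)^{\dim F_i}\cdot F_i\leq k!\,\exp\left(\frac{e^2}{\theta^2}\right),
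\]
and these cores fall into finitely many homeomorphism types.
\end{mtheorem}
\noindent In particular, the sum of the Betti numbers of a shrinker is bounded by a function of its density only. By Perelman's monotonicity formula, the theorem applies to all Type I blow-up limits of compact K\"ahler-Ricci flows on $[0,\,T)$ with a common lower bound on the initial entropy $\mu(g(0),\,T)$. We do not know whether it holds for diffeomorphism types modulo Euclidean factors.

The bound on $k$ comes from a sharp inequality. Set
\[
\theta_k:=\Theta(\PP^k)=\frac{(k+1)^k}{k!\,e^k}.
\]
This sequence is strictly decreasing, and Stirling's formula gives $\theta_k\leq e/\sqrt{2\pi(k+1)}$.

\begin{mtheorem}[Density and compact subvarieties]\label{thmB}
If a shrinker $(M,\,g,\,X)$ of dimension $n$ contains a compact analytic subset of dimension $k$, then $\Theta(M)\leq\theta_k$. Equality holds if and only if $(M,\,g)$ is holomorphically isometric to the product of the Fubini-Study metric on $\PP^k$ and the flat metric on $\C^{n-k}$.
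\end{mtheorem}
\noindent When $k=n$ and $X=0$, this is Fujita's volume bound for K\"ahler-Einstein Fano manifolds \cite{Fuj18}, which was preceded by work of Berman-Berndtsson \cite{BB17} and has been refined in \cite{LM25, LMZ26}. We use Fujita's theorem only in the case of equality.

Both theorems rest on an estimate of the density by the Ricci curvature at a single point. Let
\[
\Phi(s):=e^s\max\{1-s,\,0\},
\]
and let $\gamma$ denote the probability measure $e^{-(x_1+\dots+x_n)}\,dx$ on $\R^n_{\geq0}$.

\begin{mtheorem}[Density and the Ricci curvature at a point]\label{thmC}
Let $p$ be a zero of the soliton vector field of a shrinker $(M,\,g,\,X)$, and let $\rho_1,\ldots,\rho_n$ be the eigenvalues of $\rho_\omega$ with respect to $\omega$ at $p$. Then
\[
\Theta(M)\leq\int_{\R^n_{\geq0}}\Phi\Big(\sum_{i=1}^n\rho_i(x_i-1)\Big)\,d\gamma(x).
\]
\end{mtheorem}

The proofs also give curvature bounds in which the dimension does not appear.

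\begin{mcor}[Dimension-free curvature bounds]\label{corD}
Let $(M,\,g,\,X)$ be a shrinker with density $\Theta$, scalar curvature $R_g$, and core of dimension $k$. Then:
\begin{enumerate}[label=\textnormal{(\alph{*})}]
\item $|\Ric(g)|_g\leq\sqrt2\,e/\Theta$ at every zero of $X$.
\item The average of $R_g$ with respect to $e^{-f}\omega^n$ is at most $2k$, and hence at most $e^2/(\pi\Theta^2)$.
\end{enumerate}
\end{mcor}
\noindent The bound $2k$ is attained by $\PP^k\times\C^{n-k}$.

Let us outline the proof. To a zero $p$ of $X$ we attach an Okounkov body $P\subseteq\R^n_{\geq0}$ of $-K_M$. The density is an exponential integral over $P$, and convexity of the Ding functional bounds the first moment of this integral. Theorem \ref{thmC} follows. Testing Ding convexity against the order of vanishing at a point is the idea behind \cite{BB17, Fuj18}. The moment bound is an instance of K-semistability, for which see \cite{EZ26}, and Okounkov bodies of Fano fibrations are developed in \cite{HMQ26}. We prove directly the case that we need.

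We then take $p$ to be a \emph{maximum} of $f$ on a component of the core. At such a point every direction tangent to the component has Ricci eigenvalue at least $1$, and this yields Theorem \ref{thmB}. To bound the degree of the core, we slice $M$ by homogeneous holomorphic functions, in the manner of St\"uckrad-Vogel \cite{SV82}, and so write $\Theta(M)$ as a sum of positive contributions from subvarieties of $F$. Finally, the theorem of Angehrn-Siu \cite{AS95} maps $F$ injectively to a projective space, with degree bounded independently of $n$.

\section{Preliminaries}

Throughout, $(M,\,g,\,X)$ is a shrinker of complex dimension $n$. We write $L:=-K_M$ and $d\nu:=e^{-f}\omega^n/n!$. The volume form $\nu$ defines a hermitian metric on $L$ with curvature $\omega$. Pointwise norms of sections of $L^m$ refer to this metric, and $L^2$-norms are taken with respect to $\nu$.

\subsection{Soliton identities}
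The potential $f$ is bounded from below and grows quadratically, and the volume of $g$ grows at most polynomially \cite{CZ10}. Moreover, $R_g\geq0$ \cite{Zha09}. Our normalisation and the trace of \eqref{soliton} give
\begin{equation}\label{ids}
\mathcal{L}_X\nu=-2f\,\nu,\qquad R_g+|X|_g^2=2f+2n.
\end{equation}
Integration by parts is therefore justified, and shows that
\begin{equation}\label{means}
\int_Mf\,d\nu=0,\qquad\int_MR_g\,d\nu=2\int_M(n-f^2)\,d\nu.
\end{equation}

The flow of $JX$ is dense in a compact torus $T$ of holomorphic isometries. A zero $p$ of $X$ is fixed by $T$, so there are holomorphic coordinates $z_1,\ldots,z_n$ centred at $p$ with $X\cdot z_i=\lambda_iz_i$. We call such coordinates \emph{adapted}. The real numbers $\lambda_i$ are the eigenvalues of $\Hess_g(f)$ at $p$, so that
\begin{equation}\label{atp}
\rho_i=1-\lambda_i,\qquad f(p)=-\sum_i\lambda_i.
\end{equation}

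\subsection{The core}\label{sec-core}
We use the following form of the results of Sun-Zhang. The formula in part (ii) is also recorded in \cite[Section 1]{Zha26}.

\begin{theorem}[{\cite[Theorem 3.1 and Proposition 5.9]{SZ24}}]\label{SZ}
\leavevmode
\begin{enumerate}[label=\textnormal{(\roman{*})}]
\item There is a $T$-equivariant closed embedding of $M$ as an algebraic subvariety of some $\C^N\times\PP^{N'}$, under which $\mathcal{O}_{\PP^{N'}}(1)$ restricts to $L^{m_0}$ for some $m_0\geq1$. The coordinates $h_1,\ldots,h_N$ of $\C^N$ satisfy $X\cdot h_j=w_jh_j$ with $w_j>0$.
\item The space $R_m$ of algebraic sections of $L^m$ is the direct sum of the finite-dimensional spaces $R_{m,w}:=\{s\in R_m:\mathcal{L}_Xs=ws\}$, and
\[
\lim_{m\to\infty}m^{-n}\sum_we^{-w/m}\dim R_{m,w}=e^n\,\Theta(M).
\]
\end{enumerate}
\end{theorem}

The \emph{core} of $M$ is the reduced projective set $F:=\{h_1=\dots=h_N=0\}$. It consists of the points whose forward orbit under $X$ is bounded. In particular, it contains the zeros of $X$. Every backward orbit approaches $F$. A connected compact analytic subset of $M$ lies in a fibre of the proper map $h=(h_1,\ldots,h_N)$. Flowing this fibre backwards and using upper semicontinuity of the fibre dimension, we see that $\dim F$ is the largest dimension of a compact analytic subset of $M$.

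\begin{lemma}\label{retract}
$M$ is homotopy equivalent to $F$.
\end{lemma}

\begin{proof}
The function $|h|^2$ is proper and real algebraic, and $X\cdot|h|^2\geq2(\min_jw_j)|h|^2$. The backward flow thus gives a deformation retraction of $M$ onto $\{|h|^2\leq\varepsilon\}$. For small $\varepsilon>0$, this set deformation retracts onto $F$ \cite{Dur83}.
\end{proof}

\begin{lemma}\label{top}
Let $Z$ be an irreducible component of $F$, and let $p$ be a maximum point of $f|_Z$. Then $X(p)=0$. In adapted coordinates near $p$, we have
\[
Z=\{z_j=0\textrm{ whenever }\lambda_j>0\}.
\]
In particular, exactly $\dim Z$ of the eigenvalues $\rho_i$ at $p$ are at least $1$.
\end{lemma}

\begin{proof}
The flow preserves $Z$ and increases $f$ along non-constant orbits, so $X(p)=0$. Write $z=(z',\,y)$, where $y$ comprises the coordinates with $\lambda_j>0$, and fix a small closed polydisc about $p$.

Suppose that $q_l\in Z$, $q_l\to p$, and $y(q_l)\neq0$. The forward orbit of $q_l$ leaves the polydisc, and $|z'|$ does not increase in the meantime. The exit points accumulate at some $q\in Z\setminus\{p\}$ with $z'(q)=0$. The backward orbit of $q$ tends to $p$, so $f(q)>f(p)$, a contradiction. Hence $Z\subseteq\{y=0\}$ near $p$.

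Conversely, points of $\{y=0\}$ have bounded forward orbits and so lie in $F$. Since the germ $\{y=0\}$ is irreducible and $Z$ is a component of $F$, the two germs coincide.
\end{proof}

\subsection{Pluri-anticanonical sections}
We need two elementary estimates.

\begin{lemma}\label{level}
Let $m\geq0$ and let $s$ be a holomorphic section of $L^m$ with $\mathcal{L}_Xs=ws$. Then $(1+|f|)|s|^2$ is $\nu$-integrable, and
\[
\int_Mf|s|^2\,d\nu\leq\frac{w}{m+1}\int_M|s|^2\,d\nu.
\]
\end{lemma}

\begin{proof}
By \eqref{ids}, $\mathcal{L}_X(|s|^2\nu)=2(w-(m+1)f)|s|^2\nu$. As $X$ points out of the compact set $\{f\leq a\}$ for every regular value $a$, Stokes' theorem gives
\[
\int_{\{f\leq a\}}((m+1)f-w)|s|^2\,d\nu\leq0.
\]
The factor $(m+1)f-w$ exceeds $\frac12(1+|f|)$ outside a compact set. Both assertions follow on letting $a\to\infty$.
\end{proof}

\begin{lemma}\label{bergman}
If $s_1,s_2,\ldots$ are orthonormal holomorphic sections of $L^m$, then
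\[
\sum_j|s_j|^2\leq(1+o(1))\left(\frac{m}{2\pi}\right)^ne^f\qquad\textrm{as $m\to\infty$,}
\]
where the error term is independent of the sections and locally uniform on $M$.
\end{lemma}

\begin{proof}
It suffices to bound $|s|^2(q)$ for one section $s$ of unit norm. Choose coordinates and a frame at $q$ in which $\omega(q)$ is Euclidean and the weight of $L$ is $\frac12|z|^2+O(|z|^3)$. Then apply the submean value inequality for the radial measure $e^{-m|z|^2/2}$ on the ball of radius $m^{-1/2}\log m$.
\end{proof}

\subsection{Two positivity theorems}
The first is due to Berndtsson for pseudoconvex domains. On Stein manifolds it follows from the optimal $L^2$-extension theorem of Guan-Zhou.

\begin{theorem}[\cite{Ber06, GZ15}]\label{berndtsson}
Let $H$ be a line bundle on a Stein manifold $U$. Let $(e^{-\phi_\tau})_{\tau\in\C}$ be a smooth family of metrics on $H$ whose curvature on $\C\times U$ is semipositive. Then for each $p\in U$, the logarithm of the Bergman kernel of $K_U+H$ at $p$ with respect to $e^{-\phi_\tau}$ is subharmonic in $\tau$.
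\end{theorem}

The second is Koll\'ar's version of the theorem of Angehrn-Siu \cite{AS95}.

\begin{theorem}[{\cite[Theorems 5.8 and 5.9]{Kol97}}]\label{AS}
Let $(V,\,B)$ be a projective klt pair, $H$ a nef and big $\mathbb{Q}$-Cartier $\mathbb{Q}$-divisor, and $D$ a Cartier divisor numerically equivalent to $K_V+B+H$. Let $q_1\neq q_2$ be points of $V$. Suppose that there are numbers $c_d>0$ with
\[
\sum_{d=1}^{\dim V}\frac{2^{1/d}d}{c_d}\leq1
\]
such that $H^d\cdot Z>c_d^d$ for every irreducible subvariety $Z$ of dimension $d\geq1$ through $q_1$ or $q_2$. Then the sections of $D$ generate $D$ at $q_1$ and $q_2$ and separate these points.
\end{theorem}

\section{The convex body at a zero of the soliton vector field}\label{sec-body}

In this section, we prove Theorem \ref{thmC}. Fix a zero $p$ of $X$ and adapted coordinates at $p$. We write $\one:=(1,\ldots,1)$ and $|x|:=x_1+\dots+x_n$ for $x\in\R^n_{\geq0}$.

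\subsection{Construction of the body}
Order the exponents $\alpha\in\mathbb{Z}^n_{\geq0}$ first by $|\alpha|$ and then lexicographically. Let $\mathbf{e}:=\partial_{z_1}\wedge\dots\wedge\partial_{z_n}$. For a non-zero section $s=u\,\mathbf{e}^m\in R_m$, let $\alpha(s)$ be the smallest exponent in the Taylor series of $u$. Then $|\alpha(s)|$ is the order of vanishing of $s$ at $p$. If $s\in R_{m,w}$, then
\begin{equation}\label{weight}
w=\lambda\cdot(\alpha(s)-m\one).
\end{equation}
Let $\Gamma_m:=\{\alpha(s):0\neq s\in R_m\}$, and let $P$ be the closure of $\bigcup_{m\geq1}m^{-1}\Gamma_m$. Since $\alpha(ss')=\alpha(s)+\alpha(s')$, the set $P\subseteq\R^n_{\geq0}$ is convex.

The spaces $R_{m,w}$ lie in $L^2$ by Lemma \ref{level}, and they are mutually orthogonal by $T$-invariance. Applying the Gram-Schmidt process in each of them, starting from the largest exponent, we obtain an orthonormal basis
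\[
(s_\alpha)_{\alpha\in\Gamma_m}\quad\textrm{of $R_m$,}\qquad\alpha(s_\alpha)=\alpha,\qquad s_\alpha\in R_{m,w_\alpha},
\]
where $w_\alpha$ is given by \eqref{weight}.

\begin{lemma}\label{count}
The set $P$ has non-empty interior, $\lambda\cdot x\geq c|x|-C$ on $P$ for some $c,\,C>0$, and
\begin{equation}\label{mass}
\int_Pe^{-\lambda\cdot(x-\one)}\,dx=e^n\,\Theta(M).
\end{equation}
Moreover, $m^{-n}\sum_{\alpha\in\Gamma_m}\varphi(\alpha/m)\to\int_P\varphi\,dx$ for every continuous function $\varphi$ on $P$ that decays exponentially.
\end{lemma}

\begin{proof}
For all large $m$, the sections in $R_m$ generate $1$-jets at $p$, so $\Gamma_m$ contains $0$ and the standard basis vectors. Thus $P$ has non-empty interior, and the semigroup $\bigcup_m\{m\}\times\Gamma_m$ generates $\mathbb{Z}^{n+1}$. By \cite[Theorem 1.6]{KK12}, for each compact subset $K$ of the interior of $P$ and all large $m$, we have
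\begin{equation}\label{sandwich}
mK\cap\mathbb{Z}^n\subseteq\Gamma_m\subseteq mP\cap\mathbb{Z}^n.
\end{equation}
The first inclusion and Theorem \ref{SZ}(ii) show that the integral in \eqref{mass} is finite. An integrable log-concave function with positive integral decays exponentially, which gives the lower bound on $\lambda\cdot x$. The convergence of the Riemann sums now follows from \eqref{sandwich}, and \eqref{mass} is the case $\varphi=e^{-\lambda\cdot(x-\one)}$.
\end{proof}

\subsection{Bounds on first moments}

\begin{prop}\label{moments}
We have
\[
\int_P\lambda\cdot(x-\one)\,e^{-\lambda\cdot(x-\one)}\,dx=0\qquad\textrm{and}\qquad\int_P(|x|-n)\,e^{-\lambda\cdot(x-\one)}\,dx\leq0.
\]
\end{prop}

\begin{proof}
Fix $\tau,\,\Lambda>0$ and set $\chi(t):=\max\{e^{-\tau t}-e^{-\tau\Lambda},\,0\}$, a convex non-increasing function. In this proof, sums run over the finitely many $\alpha\in\Gamma_m$ with $w_\alpha\leq(m+1)\Lambda$. Put $B:=\sum|s_\alpha|^2$.

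Jensen's inequality and Lemma \ref{level} give $\chi(w_\alpha/(m+1))\leq\int_M\chi(f)|s_\alpha|^2\,d\nu$. Using Lemma \ref{bergman} on the compact set $\{f\leq\Lambda\}$, we find for any numbers $a_\alpha\geq0$ that
\begin{equation}\label{key}
m^{-n}\sum a_\alpha\,\chi\left(\frac{w_\alpha}{m+1}\right)\leq\frac{1+o(1)}{(2\pi)^n}\int_M\chi(f)e^f\,\frac{\sum a_\alpha|s_\alpha|^2}{1+B}\,d\nu.
\end{equation}

First take $a_\alpha=1$. Letting $m\to\infty$ and then $\Lambda\to\infty$, we obtain from Lemma \ref{count} that
\[
\int_Pe^{-\tau\lambda\cdot(x-\one)}\,dx\leq(2\pi)^{-n}\int_Me^{-\tau f}\,\frac{\omega^n}{n!}\qquad\textrm{for all $\tau>0$.}
\]
Both sides are smooth in $\tau$, and they agree at $\tau=1$ by \eqref{mass}. Their derivatives at $\tau=1$ are therefore equal. By \eqref{means}, this is the first assertion.

For the second assertion, take $\tau=1$ and consider the $T$-invariant functions
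\[
\psi_t:=\frac1m\log\Big(1+\sum e^{t|\alpha|}|s_\alpha|^2\Big),\qquad t\in\R.
\]

\begin{claim}\label{ding}
The function $\mathcal{D}(t):=-\log\int_Me^{-\psi_t}\,d\nu$ is convex, and $\mathcal{D}'(0)\leq n$.
\end{claim}

\begin{proof}[Proof of Claim \ref{ding}]
Let $\phi$ be a local weight of $L$, and let $u_\alpha$ represent $s_\alpha$ in the corresponding frame. The function
\[
\phi+\psi_{\operatorname{Re}\zeta}=\frac1m\log\Big(e^{m\phi}+\sum\big|e^{\zeta|\alpha|/2}u_\alpha\big|^2\Big)
\]
is jointly plurisubharmonic in $\zeta\in\C$ and the point of $M$. Removing from $M$ the preimage of a hyperplane of $\PP^{N'}$ that misses $p$ leaves a Stein manifold, and square-integrable holomorphic functions extend across the removed set. Since $K_M+L$ is trivial, Theorem \ref{berndtsson} shows that $\log\mathcal{K}_t$ is convex in $t$, where
\[
\mathcal{K}_t:=\sup\Big\{|u(p)|^2:u\in\mathcal{O}(M),\ \int_M|u|^2e^{-\psi_t}\,d\nu\leq1\Big\}.
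\]

Averaging $u$ over $T$ preserves $u(p)$ and does not increase its norm. The average is holomorphic and annihilated by $JX$, hence also by $X$. As every backward orbit enters a fixed compact set, the average is constant by the maximum principle. Thus $\log\mathcal{K}_t=\mathcal{D}(t)$, and $\mathcal{D}$ is convex.

Each $s_\alpha$ vanishes to order $|\alpha|$ at $p$. So for large $t$, the function $\psi_t$ is bounded from above on the coordinate ball of radius $e^{-t/2}$ about $p$, independently of $t$. This ball has $\nu$-measure comparable to $e^{-nt}$, whence $\mathcal{D}(t)\leq nt+O(1)$ as $t\to\infty$. Convexity now gives $\mathcal{D}'(0)\leq n$.
\end{proof}

Since $\psi_0\geq0$, the claim implies that
\[
\int_M\frac{\sum m^{-1}|\alpha|\,|s_\alpha|^2}{1+B}\,e^{-\psi_0}\,d\nu\leq n\,\nu(M).
\]
By Lemma \ref{bergman}, $\psi_0\to0$ uniformly on $\{f\leq\Lambda\}$ as $m\to\infty$. Also, $\chi(f)e^f\leq1$. We may therefore apply \eqref{key} with $a_\alpha=|\alpha|/m$ to conclude that
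\[
\int_P|x|\,\chi(\lambda\cdot(x-\one))\,dx\leq n(2\pi)^{-n}\nu(M)=n\,e^n\,\Theta(M).
\]
Letting $\Lambda\to\infty$ and using \eqref{mass} completes the proof.
\end{proof}

We can now give:

\begin{proof}[Proof of Theorem \ref{thmC}]
By \eqref{atp},
\[
S(x):=\sum_i\rho_i(x_i-1)=|x|-n-\lambda\cdot(x-\one).
\]
Hence $e^S\,d\gamma=e^{-n}e^{-\lambda\cdot(x-\one)}\,dx$. In these terms, \eqref{mass} and Proposition \ref{moments} say that $\Theta(M)=\int_Pe^S\,d\gamma$ and $\int_PSe^S\,d\gamma\leq0$. Consequently,
\begin{equation}\label{chain}
\Theta(M)\leq\int_P(1-S)e^S\,d\gamma\leq\int_{\{S\leq1\}}(1-S)e^S\,d\gamma=\int_{\R^n_{\geq0}}\Phi(S)\,d\gamma.\qedhere
\end{equation}
\end{proof}

\begin{corollary}\label{ricci}
At every zero of $X$, we have $\sum_i\rho_i^2\leq e^2/\Theta(M)^2$.
\end{corollary}

\begin{proof}
Let $\sigma^2:=\sum_i\rho_i^2$, which we may assume to be positive. The law of $S$ under $\gamma$ is log-concave with variance $\sigma^2$, so its density is at most $1/\sigma$ \cite[Lemma 5.5]{LV07}. Since $\int_\R\Phi=e$, Theorem \ref{thmC} gives $\Theta(M)\leq e/\sigma$.
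\end{proof}

As $|\Ric(g)|_g^2=2\sum_i\rho_i^2$, this proves Corollary \ref{corD}(a).

\section{The sharp bound on the density}

In this section, we prove Theorem \ref{thmB}.

\subsection{The inequality}

\begin{lemma}\label{prob}
If $\rho_1,\ldots,\rho_k\geq1$, then $\int\Phi(S)\,d\gamma\leq\theta_k$. Equality forces $\rho_i=1$ for $i\leq k$ and $\rho_i=0$ for $i>k$.
\end{lemma}

\begin{proof}
Under $\gamma$, the coordinates $x_i$ are independent exponential random variables of mean $1$. For $\rho\geq1$, the variable $\rho x_i$ has the same law as $x_i+\epsilon\rho x'$. Here $x'$ is a further exponential variable of mean $1$, the variable $\epsilon\in\{0,1\}$ equals $1$ with probability $1-1/\rho$, and all three are independent. This is the identity of Laplace transforms
\[
\frac{1}{1+\rho s}=\frac1{1+s}\left(\frac1\rho+\frac{1-1/\rho}{1+\rho s}\right).
\]
It follows that $S$ has the law of $\sum_{i\leq k}(x_i-1)+Y$, with $Y$ independent of $x_1,\ldots,x_k$. The variable $Y$ is constant only if $\rho=(1,\ldots,1,0,\ldots,0)$ with exactly $k$ ones. For each $y\in\R$,
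\[
\int\Phi\Big(y+\sum_{i\leq k}(x_i-1)\Big)\,d\gamma=\frac{e^{y-k}\max\{k+1-y,\,0\}^{k+1}}{(k+1)!}.
\]
The right-hand side has its unique maximum at $y=0$, where it equals $\theta_k$. Averaging over $Y$ proves the lemma.
\end{proof}

Suppose that $M$ contains a compact analytic subset of dimension $k$, so that $\dim F\geq k$. Apply Lemma \ref{top} to a component of $F$ of maximal dimension, and then apply Theorem \ref{thmC} and Lemma \ref{prob} at the resulting point. This gives
\begin{equation}\label{sharp}
\Theta(M)\leq\theta_{\dim F}\leq\theta_k.
\end{equation}

\subsection{The case of equality}
The next lemma produces holomorphic functions from interior lattice points of $P$. It grafts a toric weight into $L$, an idea taken from Witt Nystr\"om \cite{WN15}. We keep the notation of Section \ref{sec-body}, and write $e_j$ for the $j$-th standard basis vector.

\begin{lemma}\label{extend}
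If $\beta:=\one+e_j$ lies in the interior of $P$, then there is a holomorphic function $u$ on $M$ with $\partial_{z_j}u(p)\neq0$.
\end{lemma}

\begin{proof}
After passing to powers, we can find $m\geq1$, $\delta>0$, and finitely many sections $u_l\,\mathbf{e}^m\in R_m$ with exponents $\alpha_l$ such that the convex hull of the points $\alpha_l/m$ contains the Euclidean ball of radius $2\delta$ about $\beta$. Normalise their leading coefficients to be $1$. Put $b_i:=1+\eta^i$, with $\eta>0$ so small that $\alpha_l$ is the only exponent of $u_l$ minimising $b\cdot\alpha$.

For $\tau>0$, introduce the rescaled coordinates $v_i:=\tau^{-b_i}z_i$ and set $\zeta_i:=\log|v_i|^2$. Let $\phi$ be the weight of $L$ in the frame $\mathbf{e}$. Then
\[
\phi_\tau:=\frac1m\log\Big(e^{m\phi}+\sum_l\tau^{-2b\cdot\alpha_l}|u_l|^2\Big)
\]
is the weight in this frame of a smooth metric on $L$, defined on all of $M$, with positive curvature. As $\tau\to0$, it converges locally uniformly in $v$ to a continuous function $\phi_0$ with $\phi_0\geq\beta\cdot\zeta+2\delta\|\zeta\|$.

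Let $\Psi:=\beta\cdot\zeta+\delta(1+\|\zeta\|^2)^{1/2}$, which is strictly plurisubharmonic on $(\C^*)^n$. Given $r>1$, choose $C$ with $\phi_0-C<\Psi-2$ on $\{\|\zeta\|\leq r+1\}$. Then choose $r'>r+1$ with $\phi_0-C>\Psi+2$ near $\{\|\zeta\|=r'\}$. For small $\tau$, replace $\phi_\tau-C$ on $\{\|\zeta\|\leq r'\}$ by its regularised maximum with $\Psi$. The result is a smooth positively curved metric on $L$ with weight $\Psi$ on $\{\|\zeta\|\leq r+1\}$.

Let $\chi(\zeta)$ be a cut-off function equal to $1$ for $\|\zeta\|\leq r$ and to $0$ for $\|\zeta\|\geq r+1$, with gradient at most $2$. Then $|\bar\partial\chi|^2_{i\partial\bar\partial\Psi}=O(r^3)$. Up to a constant, the product of $|v_j|^2e^{-\Psi}$ with Lebesgue measure in $v$ pushes forward to $e^{-\delta(1+\|\zeta\|^2)^{1/2}}d\zeta$.

View functions as $L$-valued $(n,0)$-forms. The $L^2$-estimate on the complete K\"ahler manifold $M$ \cite{Dem82} provides a solution of $\bar\partial u'=\bar\partial(\chi v_j)$ on $M$. Its squared $L^2$-norm over $\{\|\zeta\|<1\}$, measured in the coordinates $v$, is $O(r^{n+2}e^{-\delta r})$ with a constant independent of $r$ and $\tau$. The function $u:=\chi v_j-u'$ is holomorphic on $M$. For large $r$, it is so close to $v_j$ on this Reinhardt domain that the coefficient of $v_j$ in its Taylor series is non-zero.
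\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
The inequality is \eqref{sharp}, and $\Theta(\PP^k\times\C^{n-k})=\theta_k$. Suppose conversely that $\Theta(M)=\theta_k$. Then $\dim F=k$. At the point $p$ used to derive \eqref{sharp}, Lemma \ref{prob} gives $\lambda_i=0$ for $i\leq k$ and $\lambda_i=1$ for $i>k$. Equality holds throughout \eqref{chain}, so for every choice of adapted coordinates with this numbering,
\[
P=\{x\in\R^n_{\geq0}:x_1+\dots+x_k\leq k+1\}.
\]
In particular, $\one+e_j$ is an interior point of $P$ for all $j>k$.

Consider the holomorphic functions $u$ on $M$ with $X\cdot u=u$. We claim that their differentials at $p$ span $\langle dz_{k+1},\ldots,dz_n\rangle$. If not, then after a linear change of $z_{k+1},\ldots,z_n$, they all satisfy $\partial_{z_n}u(p)=0$. Lemma \ref{extend} gives a holomorphic function with non-zero $z_n$-derivative at $p$. Its Fourier component for the character of $T$ carried by $z_n$ has the same derivative and satisfies $X\cdot u=u$, a contradiction.

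So there are $n-k$ such functions with independent differentials. They lie in $L^2(\nu)$ by Lemma \ref{level} and satisfy $\Delta_gu-X\cdot u=-u$. In view of \eqref{soliton}, their real and imaginary parts realise equality in the Bakry-\'Emery eigenvalue bound, and therefore have vanishing Hessian \cite{CZ17}. It follows that $M$ is holomorphically isometric to $M'\times\C^{n-k}$, where $M'$ is the common zero set of these functions.

The connected $k$-dimensional manifold $M'$ contains $F$, so $M'=F$ is compact. By Lemma \ref{top}, $X$ vanishes on $M'$ near $p$, and hence everywhere on $M'$. Thus $M'$ is a K\"ahler-Einstein Fano manifold of density $\theta_k$, that is, of degree $(-K_{M'})^k=(k+1)^k$. By \cite{Fuj18}, $M'\cong\PP^k$, and by \cite{BM87}, its metric is the Fubini-Study metric.
\end{proof}

\section{Boundedness of the core}

In this section, we prove Theorem \ref{thmA} and Corollary \ref{corD}(b). Set $k:=\dim F$. Let $F_i$ denote the irreducible components of $F$, let $d_i:=\dim F_i$, and let $p_i$ be a maximum point of $f|_{F_i}$.

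\subsection{Decomposition of the Duistermaat-Heckman measure}
For an irreducible $T$-invariant subvariety $V\subseteq M$ of dimension $d$, let $\DHm_V$ be the pushforward under $f$ of the measure $(\omega/2\pi)^d/d!$ on $V$. Extend this definition linearly to invariant cycles. Let $\sigma_0$ be the Dirac mass at $0$, and for $j\geq1$ let $\sigma_j$ be the measure $t^{j-1}dt/(j-1)!$ on $(0,\,\infty)$. Then $\sigma_j*\sigma_l=\sigma_{j+l}$.

\begin{lemma}\label{slice}
Let $u$ be a holomorphic function on $M$ with $X\cdot u=wu$ and $w>0$. Suppose that $u$ does not vanish identically on $V$, and let $D$ be the divisor of $u|_V$. Then $\DHm_V=w^{-1}\DHm_D*\,\sigma_1$.
\end{lemma}

\begin{proof}
Let $\chi$ be a smooth function on $\R$ vanishing near $+\infty$, and set $\varphi_\varepsilon:=\log(|u|^2+\varepsilon)$. Since $X$ is tangent to $V$, on the regular part of $V$ we have
\[
i\partial f\wedge\bar\partial\varphi_\varepsilon\wedge\frac{\omega^{d-1}}{(d-1)!}=(X^{0,1}\cdot\varphi_\varepsilon)\frac{\omega^d}{d!}=\frac{w|u|^2}{|u|^2+\varepsilon}\,\frac{\omega^d}{d!}.
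\]
As $f$ is proper, Stokes' theorem on $V$ gives
\[
\int_V\chi(f)\,i\partial\bar\partial\varphi_\varepsilon\wedge\frac{\omega^{d-1}}{(d-1)!}=-\int_V\chi'(f)\frac{w|u|^2}{|u|^2+\varepsilon}\,\frac{\omega^d}{d!}.
\]
Let $\varepsilon\to0$. By the Poincar\'e-Lelong formula, $\int\chi\,d\DHm_D=-w\int\chi'\,d\DHm_V$. This is the stated identity, tested against $-\chi'$.
\end{proof}

\begin{prop}\label{decomp}
There are finitely many irreducible $T$-invariant subvarieties $Z\subseteq F$ and numbers $c_Z>0$ such that
\begin{equation}\label{vogel}
\DHm_M=\sum_Zc_Z\,\DHm_Z*\,\sigma_{n-\dim Z}.
\end{equation}
Each $F_i$ occurs in this sum, and $c_{F_i}\geq\prod_{\lambda_j>0}\lambda_j^{-1}$, where the $\lambda_j$ are taken at $p_i$.
\end{prop}

\begin{proof}
We expand $\DHm_V$ for each irreducible invariant $V$ by induction on $\dim V$. If $V\subseteq F$, then we leave $\DHm_V$ as it is. This covers $\dim V=0$, because fixed points lie in $F$. If $V\not\subseteq F$, then one of the functions $h_j$ does not vanish identically on $V$. We apply Lemma \ref{slice} to it and expand each component of the divisor, these components being invariant. Taking $V=M$ gives \eqref{vogel}.

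Now fix $i$. Write the adapted coordinates at $p_i$ as $(z',\,y_1,\ldots,y_c)$, where the $y_j$ are those with positive weights $\lambda_1,\ldots,\lambda_c$. By Lemma \ref{top}, $F_i=\{y=0\}$ near $p_i$, and $c=n-d_i$. Choose positive integers $q,q_1,\ldots,q_c$ with $q_j/q\geq\lambda_j$, and consider the finite flat map
\[
\kappa(z',\,t):=(z',\,t_1^{q_1},\ldots,t_c^{q_c}).
\]
For an effective cycle $V$ of pure dimension $d_i+r$, define
\[
\mathfrak{m}(V):=\frac{q^r}{q_1\cdots q_c}\,\mult_{\{t=0\}}(\kappa^*V),
\]
where the multiplicity is taken at a general point of $\{t=0\}$. This number is additive in $V$, and vanishes unless the support of $V$ contains $F_i$. Moreover, $\mathfrak{m}(F_i)=1$ and $\mathfrak{m}(M)=\prod_j(q/q_j)$.

\begin{claim}\label{multiplicity}
In the situation of Lemma \ref{slice}, $\mathfrak{m}(D)\geq w\,\mathfrak{m}(V)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{multiplicity}]
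Every monomial $(z')^ay^b$ in the Taylor series of $u$ at $p_i$ has weight $w$. The coordinates $z'$ have non-positive weights, so $\sum_j\lambda_jb_j\geq w$. Hence $u\circ\kappa$ vanishes to order at least $qw$ along $\{t=0\}$. The cycle $\kappa^*D$ is the proper intersection of $\kappa^*V$ with the divisor of $u\circ\kappa$. Its multiplicity is therefore at least $qw$ times that of $\kappa^*V$ \cite[Section 12.4]{Ful98}. Since $\dim D=\dim V-1$, the claim follows.
\end{proof}

We deduce by induction that the coefficient of $F_i$ in the expansion of $\DHm_V$ is at least $\mathfrak{m}(V)$. Indeed, if $V\subseteq F$, then $V$ contains $F_i$ only when $V=F_i$. If $V\not\subseteq F$, then the coefficient is at least $w^{-1}\mathfrak{m}(D)\geq\mathfrak{m}(V)$. Thus $c_{F_i}\geq\prod_j(q/q_j)$. The expansion does not depend on $q$ or the $q_j$, so we may let $q_j/q\to\lambda_j$.
\end{proof}

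\begin{proof}[Proof of Corollary \ref{corD}\textnormal{(b)}]
Multiply \eqref{vogel} by $e^{-t}$ and normalise. This exhibits the law of $f$ under $\nu/\nu(M)$ as a convex combination of convolutions. Each convolution has as a factor the probability measure $e^{-t}\sigma_{n-\dim Z}$, whose variance is $n-\dim Z\geq n-k$. The variance of $f$ is therefore at least $n-k$. By \eqref{means}, the average of $R_g$ is at most $2k$. The second bound follows from Theorem \ref{thmB}.
\end{proof}

\subsection{The degree of the core}

\begin{prop}\label{degree}
We have $\sum_iL^{d_i}\cdot F_i\leq k!\,\exp(e^2/\Theta(M)^2)$.
\end{prop}

\begin{proof}
Integrate $e^{-t}$ against \eqref{vogel} and keep only the terms $Z=F_i$. The measure $\DHm_{F_i}$ has mass $(L^{d_i}\cdot F_i)/d_i!$ and is supported in $\{t\leq f(p_i)\}$. By \eqref{atp},
\[
\Theta(M)\geq\sum_i\frac{L^{d_i}\cdot F_i}{d_i!}\prod_{\lambda_j>0}\frac{e^{\lambda_j-1}}{\lambda_j}\prod_{\lambda_j\leq0}e^{\lambda_j-1},
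\]
where the $\lambda_j$ in the $i$-th term are taken at $p_i$. Each factor in the first product is at least $1$. For the second product, Corollary \ref{ricci} gives
\[
\sum_{\lambda_j\leq0}(1-\lambda_j)=\sum_{\rho_j\geq1}\rho_j\leq\sum_j\rho_j^2\leq\frac{e^2}{\Theta(M)^2}.
\]
Since $d_i\leq k$, and $\Theta(M)\leq1$ by \eqref{sharp}, the result follows.
\end{proof}

\subsection{Separation of points}
The exponent in the next statement depends on $k$ but not on $n$.

\begin{prop}\label{separate}
The sections of $L^{k^2+k+1}$ generate this bundle along $F$ and separate the points of $F$.
\end{prop}

\begin{proof}
We may assume that $k\geq1$, as $F$ is connected by Lemma \ref{retract} and the case of a point is trivial. Let $\overline M$ be a log resolution of the closure of $M$ in $\PP^N\times\PP^{N'}$ that is an isomorphism over $M$, so that $\partial M:=\overline M\setminus M$ is a simple normal crossing divisor. Let $H_1$ and $H_2$ be the pullbacks of the hyperplane classes of the two factors. For $\ell:=k^2+k+2$ and a large integer $a$, set
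\[
H:=\frac{\ell}{m_0}(aH_1+H_2).
\]
This class is nef and big. It restricts to $L^\ell$ on $M$, so $H\sim_{\mathbb{Q}}-\ell K_{\overline M}+E$ for some $\mathbb{Q}$-divisor $E$ supported on $\partial M$. Put
\[
B:=\lceil E\rceil-E,\qquad D:=(1-\ell)K_{\overline M}+\lceil E\rceil.
\]
Then $(\overline M,\,B)$ is klt, $D$ is numerically equivalent to $K_{\overline M}+B+H$, and $D|_M=L^{\ell-1}$.

Let $Z\subseteq\overline M$ be an irreducible subvariety of dimension $d\geq1$ that meets $F$. If $Z\subseteq F$, then $d\leq k$ and $H^d\cdot Z=\ell^d(L^d\cdot Z)\geq\ell^d$. Otherwise, the image of $Z$ in $\PP^N$ is not a point, and so
\[
H^d\cdot Z\geq\left(\frac{\ell}{m_0}\right)^d(a-1)\,H_1\cdot(H_1+H_2)^{d-1}\cdot Z\geq\left(\frac{\ell}{m_0}\right)^d(a-1).
\]

Take $c_d:=\ell-1$ for $d\leq k$. Then $\sum_{d\leq k}2^{1/d}d/c_d\leq k(k+1)/(\ell-1)<1$. We can therefore choose $c_d$ for $k<d\leq n$ so large that the full sum is at most $1$. For $a$ sufficiently large, $H^d\cdot Z>c_d^d$ for all $Z$ as above. Theorem \ref{AS} now applies to any two points of $F$.
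\end{proof}

We conclude with:

\begin{proof}[Proof of Theorem \ref{thmA}]
Suppose that $\Theta(M)\geq\theta$. By Theorem \ref{thmB}, $\theta\leq\theta_k\leq e/\sqrt{2\pi(k+1)}$, which is the stated bound on $k$. The bound on the degree is Proposition \ref{degree}.

Proposition \ref{separate} gives an injective morphism from $F$ to a projective space, under which $\mathcal{O}(1)$ pulls back to $L^{k^2+k+1}$. The secant variety of the image has dimension at most $2k+1$. After a general linear projection, we may therefore assume that the target is $\PP^{2k+1}$. The morphism is a homeomorphism onto its image $F'$, and the degrees of the components of $F'$ add up to at most
\[
\delta:=\big\lceil(k^2+k+1)^k\,k!\,\exp(e^2/\theta^2)\big\rceil.
\]
It follows that $F'$ is the common zero set of a linear space of forms of degree $\delta$ on $\PP^{2k+1}$. For fixed $k$ and $\delta$, these zero sets are the fibres of a single semi-algebraic family, so they have finitely many homeomorphism types by Hardt's triviality theorem \cite{Har80}.

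Both $k$ and $\delta$ are bounded in terms of $\theta$ alone. Hence the cores have finitely many homeomorphism types, and Lemma \ref{retract} completes the proof.
\end{proof}

\end{document}
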